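\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amscd,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Link}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ClSp}{|\Link|^{\wedge}_p}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hf}{\hat{f}}
\newcommand{\Ainj}{A_{\mathrm{inj}}}
\newcommand{\Anon}{A_{\mathrm{non}}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Aut}{Aut}
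\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Retractive transfers over arbitrary finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Haynes Miller that every retractive
transfer triple $(f,t,X)$ over a finite $p$-group $S$ comes from a
$p$-local finite group over $S$ with classifying space $X$. This was
shown by Ragnarsson for elementary abelian $S$, and by Ragnarsson and
Stancu under additional assumptions on the maps from classifying
spaces into $X$.

Our theorem needs less than the conjecture provides. Let $X$ be any
space, let $f\colon BS\to X$ be any map, and suppose that some
$p$-complete stable map from $X$ to $BS$ induces an $H^*(X)$-linear
retraction of $f^*$ in mod $p$ cohomology. We show that $X$ is
$p$-good, and that its $p$-completion is the classifying space of a
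$p$-local finite group over a retract of $S$. Examples show that
neither the stable map nor the linearity can be dispensed with.
\end{abstract}

\maketitle

\section*{Introduction}

The $p$-local finite groups of Broto, Levi and Oliver \cite{BLO2} are
algebraic models for a class of spaces which includes the
$p$-completed classifying spaces of finite groups. Such an object is a
triple $(S,\F,\Link)$, made up of a finite $p$-group, a saturated
fusion system and a centric linking system. Its classifying space
$\ClSp$ receives a map $\theta$ from $BS$ which plays the part of the
inclusion of a Sylow subgroup.

Miller proposed that the maps $\theta$ can be recognized by their
transfers. The proposal was formulated by Ragnarsson \cite{R} in terms
of \emph{retractive transfer triples} $(f,t,X)$. Here $X$ is a
$p$-complete nilpotent space with finite fundamental group,
$f\colon BS\to X$ is a homotopy monomorphism, and $t$ is a stable
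section of $f$ that satisfies Frobenius reciprocity in the stable
homotopy category. Ragnarsson proved that every $p$-local finite group
gives such a triple, and that every triple over an elementary abelian
group arises in this way. Miller's conjecture is that the latter holds
over all finite $p$-groups.

The strongest result on the conjecture known to us is due to
Ragnarsson and Stancu \cite{RS}. They discovered that Frobenius
reciprocity in the double Burnside ring forces saturation, and used
this to attach a saturated fusion system to the stable idempotent
$t\circ f$. For triples satisfying a dominance condition, they then
reduced the conjecture to two unstable assertions: that stabilization
$[BP,X]\to\{BP_+,X_+\}$ is injective for all $P\leq S$, and that $f$
preserves centric subgroups. Chermak \cite{Ch} later proved that every
saturated fusion system has a unique classifying space, but this does
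not provide a map between that space and $X$.

In this paper we prove Miller's conjecture (Corollary
\ref{cor:Miller}) as a case of a stronger statement (Theorem
\ref{thm:main}). In the latter, Frobenius reciprocity is required only
in mod $p$ cohomology, and there are no assumptions of completeness,
nilpotence, finiteness of the fundamental group or injectivity of $f$.

There are two main steps. In Section \ref{sec:maps} we show that
whenever $f$ has a stable section, $X$ inherits from $BS$ a form of
the Segal conjecture. This computes the continuous cohomology of
$\Map(BP,X^\wedge_p)$ for every finite $p$-group $P$, and it uses no
reciprocity. In Section \ref{sec:fusion} we use reciprocity in
cohomology to replace the given section by one built entirely from the
fusion system of $f$, and deduce saturation. The homotopy type of
$X^\wedge_p$ is then identified in Section \ref{sec:homotopy}, and
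Section \ref{sec:examples} shows that both of our hypotheses are
needed.

Several of the techniques have a history. Studying maps out of $BP$ by
induction on $|P|$, through homotopy fixed points, is the method of
Dwyer--Zabrodsky \cite{DZ}, and we carry it out with the functors of
Lannes \cite{Lan}. The Segal conjecture was used to control unstable
homotopy fixed points by Carlsson \cite{Car2}, and recently by
Burklund--Subramanian \cite{BS}. (Other recent extensions of the Segal
conjecture to large objects \cite{Nik,Sub} are not needed here.)
Functors on the Burnside category similar to those of
\S\ref{sub:Segal} are studied in \cite{RSS}. Our treatment of kernels
follows Dwyer--Wilkerson \cite{DW1,DW2}, and the counting argument
which ends the proof of saturation is a version of the one of Puig
\cite{Puig} and Ragnarsson--Stancu \cite{RS}.

\section{A review of the tools}

We fix a prime $p$ and a group $C$ of order $p$. Cohomology has
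coefficients in $\Fp$. We work in the $\infty$-categories of spaces
and spectra, so limits and colimits of these are homotopy limits and
colimits. For a space $Y$ we write $\widehat Y$ for the Bousfield--Kan
$p$-completion and $\Sph[Y]$ for the $p$-completion of the spectrum
$\Sigma^\infty_+Y$. A map of spaces and the induced map of spectra
have the same name. We use freely that a cohomology isomorphism
between bounded below $p$-complete spectra is an equivalence.

\subsection{$p$-local finite groups}
For the basic definitions see \cite{BLO2} or \cite[\S1]{R}. We write
$c_g(u)=gug^{-1}$, we write $\iota_P$ for the inclusion of a subgroup
$P\leq S$, and $\Rep(P,G)$ for the set of $G$-conjugacy classes of
homomorphisms $P\to G$. Thus
\[ \Map(BP,BG)\simeq\coprod_{[\rho]\in\Rep(P,G)}BC_G(\rho P). \]
A map $g\colon BS\to Y$ determines a fusion system $\F_{S,g}(Y)$ over
$S$. Its morphisms are the injections $\varphi\colon P\to Q$ with
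$g|_{BQ}\circ B\varphi\simeq g|_{BP}$.

Let $\F$ be a fusion system over $S$. Homomorphisms
$\rho,\sigma\colon P\to S$ are \emph{$\F$-equivalent} if
$\sigma=\psi\rho$ for some $\psi\in\Hom_\F(\rho P,S)$. A class
$a\in H^*(BS)$ is \emph{$\F$-stable} if $\psi^*a=\iota_P^*a$ for all
$P\leq S$ and $\psi\in\Hom_\F(P,S)$. The orbit category
$\mathcal O(\F^c)$ has the $\F$-centric subgroups as objects, and its
morphism sets $\Rep_\F(P,Q)$ are the images of $\Hom_\F(P,Q)$ in
$\Rep(P,Q)$. We need the following facts.
\begin{itemize}
\item[(F1)] $\F$ is saturated if every subgroup of $S$ is
$\F$-isomorphic to a subgroup $P'$ with these two properties:
$\Aut_S(P')$ is a Sylow $p$-subgroup of $\Aut_\F(P')$, and every
$\F$-isomorphism $\psi\colon P''\to P'$ extends to an $\F$-morphism
$N_\psi\to S$, where
$N_\psi=\{n\in N_S(P'')\mid\psi c_n\psi^{-1}\in\Aut_S(P')\}$
(\cite{RoSh}, \cite[\S I.2]{AKO}).
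\item[(F2)] If $(S,\F,\Link)$ is a $p$-local finite group, then
$|\Link|$ is $p$-good and $\theta^*$ maps $H^*(|\Link|)$
isomorphically onto the $\F$-stable classes. Moreover $(S,\F,\Link)$
is isomorphic to the triple
$(S,\F_{S,\theta}(\ClSp),\Link^c_{S,\theta}(\ClSp))$ constructed from
$\theta$ \cite[Proposition 1.12, Theorem 5.8, \S7]{BLO2}.
\item[(F3)] If $\F$ is saturated and $\widetilde B$ is a functor from
$\mathcal O(\F^c)$ to spaces that lifts the functor $P\mapsto BP$ to
the homotopy category, then $\colim\widetilde B\simeq|\Link|$ under
$BS$, for some centric linking system $\Link$ associated to $\F$
(\cite[\S2]{BLO2}, \cite[Proposition 4.6]{BLO3}).
\end{itemize}

\subsection{Towers and Lannes's functors}
A space is \emph{$p$-finite} if it has finitely many components, each
with finitely many nontrivial homotopy groups, all of them finite
$p$-groups. Such a space $Y$ has cohomology of finite type, and
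$\Map(BP,Y)$ is again $p$-finite for a finite $p$-group $P$. For a
tower $\{Y_s\}$ of $p$-finite spaces there are no $\lim^1$ terms. So
$\pi_0\lim Y_s=\lim\pi_0Y_s$, and each component of the limit is the
limit of the corresponding components.

Let $Y$ be connected, with cohomology of finite type. A \emph{model}
for $Y$ is a tower $\{Y_s\}$ of connected $p$-finite spaces under $Y$
such that $\colim H^*(Y_s)\to H^*(Y)$ is an isomorphism.
\begin{itemize}
\item[(T)] Models exist, and every model gives an equivalence
$\widehat Y\to\lim Y_s$.
\end{itemize}
This is the tower lemma of \cite[III.6]{BK}. A model is obtained from
Postnikov sections of the stages of the Bousfield--Kan tower.

\begin{lemma}\label{lem:limit}
Let $\{Y_s\}$ be a tower of $p$-finite spaces such that
$\colim H^*(Y_s)$ has finite type. Then $E=\lim\Sph[Y_s]$ is
$p$-complete and bounded below, and $\colim H^*(Y_s)\cong H^*(E)$.
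\end{lemma}
\begin{proof}
A sequential limit of connective $p$-complete spectra is $p$-complete
and has no homotopy below degree $-1$. Since $H\Fp$ has a cell
structure with finite skeleta, smashing with it commutes with such
limits. The groups $H_n(Y_s)$ are finite, so $H_n(E)=\lim H_n(Y_s)$.
This is the dual of the finite-dimensional space $\colim H^n(Y_s)$.
\end{proof}

Lannes's functor $T$ is left adjoint to $H^*(BC)\otimes-$ on unstable
modules over the Steenrod algebra. His functor $\Fix$ is left adjoint
to $H^*(BC)\otimes-$ regarded as a functor from unstable modules to
unstable $H^*(BC)$-modules. In particular both preserve colimits, and
$\Fix(H^*(BC)\otimes M)=TM$. We write $H^*_C$ for Borel cohomology.
\begin{itemize}
\item[(L1)] $T$ is exact and commutes with tensor products, and the
natural map $M\to TM$ is an isomorphism when $M$ is finite.
\item[(L2)] If $Y$ is $p$-finite, evaluation induces an isomorphism
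$TH^*(Y)\cong H^*(\Map(BC,Y))$. If $C$ acts on $Y$, the map
$BC\times Y^{hC}\to Y_{hC}$ induces an isomorphism
$\Fix H^*_C(Y)\cong H^*(Y^{hC})$.
\end{itemize}
See \cite{Lan}, and also \cite{DS,Mor} for (L2). The second half of
(L2) is obtained by applying the first to $Y_{hC}$, as in
\cite[\S4]{Lan}.

\subsection{The Segal conjecture}\label{sub:Segal}
Let $P$ be a finite $p$-group and $E$ a $p$-complete spectrum. Let
$b_PE=F(EP_+,E)$ be the Borel complete genuine $P$-spectrum associated
to the trivial action on $E$. All geometric fixed points $\Phi$ will
be $p$-completed. Put
\[ E^{\tau P}=\Phi^P(b_PE). \]
This is an exact functor of $E$, and there is a natural map
$E^{hP}=(b_PE)^P\to E^{\tau P}$. For a space $Y$ we obtain natural
maps
\begin{equation}\label{eq:lambda}
 \Sph[\Map(BP,Y)]\longrightarrow\Sph[Y]^{hP}
 \longrightarrow\Sph[Y]^{\tau P}.
\end{equation}
If $Q$ is normal in $P$, then $E^{\tau Q}$ underlies the genuine
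$P/Q$-spectrum $\Phi^Q(b_PE)$, and the maps \eqref{eq:lambda} for $Q$
are $P/Q$-equivariant.

We use Carlsson's theorem \cite{Car} in the following forms, due to
Lewis--May--McClure \cite{LMM} (see also \cite{MSZ}). Let $S$ be a
finite $p$-group.
\begin{itemize}
\item[(S1)] The ring $A=[\Sph[BS],\Sph[BS]]$ is a free $\Zp$-module.
A basis is given by the maps $[Q,\varphi]=B\varphi\circ\tr_Q$, one for
each conjugacy class of pairs $Q\leq S$, $\varphi\colon Q\to S$. Here
$\tr_Q\colon\Sph[BS]\to\Sph[BQ]$ is the transfer.
\item[(S2)] The natural map $\Sigma^\infty_+\Map(EP,BS)\to
b_P\Sph[BS]$ of genuine $P$-spectra is an equivalence after
$p$-completion.
\end{itemize}
The $P$-space $\Map(EP,BS)$ in (S2) is the classifying space for
$P$-equivariant principal $S$-bundles. Applying $\Phi^P$ to (S2) shows
that the composite \eqref{eq:lambda} is an equivalence for $Y=BS$, and
we treat it as an identification. Thus $x\in A$ induces a self-map
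$x^{\tau P}$ of $\Sph[\Map(BP,BS)]$, depending $\Zp$-linearly on $x$.

\begin{lemma}\label{lem:span}
The map $[Q,\varphi]^{\tau P}$ is the transfer of the finite covering
$\Map(BP,BQ)\to\Map(BP,BS)$, followed by $\Map(BP,B\varphi)$. Over the
component of $\rho$, this covering corresponds to the
$C_S(\rho P)$-set $(S/Q)^{\rho P}$.
\end{lemma}
\begin{proof}
The map $\Map(EP,BQ)\to\Map(EP,BS)$ is a $P$-equivariant covering with
fibre $S/Q$. Its restriction to the constant maps is $BQ\to BS$ with
trivial action. So the Borel completion of its equivariant transfer
\cite[Chapter IV]{LMS} is $b_P(\tr_Q)$. Geometric fixed points take
the transfer of an equivariant finite covering to the transfer of the
covering of fixed points, since the Pontryagin--Thom collapse commutes
with passage to fixed points. The factor $B\varphi$ is handled by
naturality of \eqref{eq:lambda}. The last assertion is covering space
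theory.
\end{proof}

We write $x_P$ for the endomorphism of the free module
$\Zp\Rep(P,S)$ induced by $x^{\tau P}$ on $\pi_0$. Then
$(xy)_P=x_Py_P$, and
\begin{equation}\label{eq:marks}
 [Q,\varphi]_P[\rho]=\sum_{gQ\in(S/Q)^{\rho P}}[\varphi c_g^{-1}\rho].
\end{equation}
The \emph{terms} of $x\in A$ are the basis elements occurring in $x$
with nonzero coefficient, and the \emph{order} of $[Q,\varphi]$ is
$|Q|$. If $[Q,\varphi]$ is a term of $x$ of largest order, then by
\eqref{eq:marks} the coefficient of $[\varphi]$ in $x_Q[\iota_Q]$ is a
positive integer multiple of the coefficient of $[Q,\varphi]$ in $x$.
Hence:
\begin{itemize}
\item[(M)] If $x_P[\iota_P]=0$ for all $P\leq S$ with $|P|\geq n$,
then every term of $x$ has order less than $n$.
\end{itemize}

\section{Cohomological transfers}\label{sec:setting}

We first recall the definitions of \cite[\S2]{R}. A map
$f\colon BS\to X$ is a \emph{homotopy monomorphism} if $H^*(BS)$ is a
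finitely generated $H^*(X)$-module. A \emph{retractive transfer} of
$f$ is a map $t\colon\Sigma^\infty_+X\to\Sigma^\infty_+BS$ with
\[ f\circ t\simeq\id\qquad\text{and}\qquad
 (1\wedge t)\circ\Delta_X\simeq(f\wedge1)\circ\Delta_{BS}\circ t. \]
A \emph{retractive transfer triple} $(f,t,X)$ over $S$ consists of a
homotopy monomorphism $f$ into a connected, $p$-complete, nilpotent
space $X$ with finite fundamental group, and a retractive transfer of
$f$. We retain only the following part of this structure.

\begin{definition}
A \emph{cohomological transfer} of a map $f\colon BS\to X$ is a map
$t\colon\Sph[X]\to\Sph[BS]$ such that $t^*(1)=1$ and
\[ t^*(f^*(a)\,b)=a\,t^*(b)\qquad
 \text{for all } a\in H^*(X),\ b\in H^*(BS). \]
\end{definition}

The $p$-completion of a retractive transfer is a cohomological
transfer. By a \emph{stable section} of $f$ we mean a map
$t\colon\Sph[X]\to\Sph[BS]$ with $ft\simeq\id$. If $t$ is a
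cohomological transfer, then $ft$ induces the identity in cohomology
and is therefore an equivalence. Replacing $t$ by $t(ft)^{-1}$, which
does not change $t^*$, we may and will assume that cohomological
transfers are stable sections.

We write $\hf\colon BS\to\hX$ for the composite of $f$ with the
completion map. The \emph{kernel} of a map $g\colon BP\to\hX$ is the
set
\[ \ker g=\{u\in P\mid g|_{B\langle u\rangle}\text{ is null-homotopic}\}. \]

\begin{theorem}\label{thm:main}
Let $S$ be a finite $p$-group, let $X$ be a space, and let
$f\colon BS\to X$ be a map which has a cohomological transfer. Then
the following hold.
\begin{itemize}
\item[(i)] $\ker\hf$ is a normal subgroup of $S$ and has a complement
$S_0$. If $r\colon S\to S_0$ is the projection and $f_0=f|_{BS_0}$,
then $\hf\simeq\hf_0\circ Br$.
\item[(ii)] The fusion system $\F=\F_{S_0,\hf_0}(\hX)$ is saturated.
\item[(iii)] There are a centric linking system $\Link$ associated to
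$\F$ and a homotopy equivalence $h\colon\ClSp\to\hX$ with
$h\circ\theta\simeq\hf_0$.
\item[(iv)] $X$ is $p$-good, and $f_0^*$ maps $H^*(X)$ isomorphically
onto the $\F$-stable classes in $H^*(BS_0)$.
\end{itemize}
\end{theorem}
\begin{proof}
We assemble results from the next three sections. Proposition
\ref{prop:complement} gives (i), and shows that $f_0$ has a
cohomological transfer. As $\ker\hf_0=1$, we may assume for the rest
that $S=S_0$. Then (ii) is Proposition \ref{prop:saturated}, while
(iii) and (iv) are Proposition \ref{prop:equivalence}.
\end{proof}

The homotopy in (iii) can be made pointed, by deforming $h$ along the
track of the basepoint. The implication (b)$\Rightarrow$(a) below is
Miller's conjecture. For elementary abelian $S$ it is
\cite[Theorem 2.4]{R}.

\begin{corollary}\label{cor:Miller}
For a finite $p$-group $S$, a $p$-complete space $X$ and a map
$f\colon BS\to X$, the following are equivalent.
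\begin{itemize}
\item[(a)] $(S,\F_{S,f}(X),\Link^c_{S,f}(X))$ is a $p$-local finite
group whose classifying space is equivalent to $X$ under $BS$.
\item[(b)] $f$ is part of a retractive transfer triple $(f,t,X)$.
\item[(c)] $f$ has a cohomological transfer, and $f|_{BV}$ is
essential for every subgroup $V\leq S$ of order $p$.
\end{itemize}
The assignment $f\mapsto\F_{S,f}(X)$ is a bijection from the
equivalence classes of such spaces under $BS$ to the saturated fusion
systems over $S$.
\end{corollary}
\begin{proof}
That (a) implies (b) is \cite[Theorem 5.1]{R}. If (b) holds and
$V\leq S$ has order $p$, then $H^*(BV)$ is finitely generated over
$H^*(BS)$, hence over $H^*(X)$. So $f|_{BV}$ is essential, and (c)
holds. If (c) holds, then $\ker f=1$, and (a) follows from Theorem
\ref{thm:main} and (F2). The last statement now follows from the
existence and uniqueness of centric linking systems \cite{Ch}.
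\end{proof}

Chermak's theorem is used only for that last statement. In Theorem
\ref{thm:main} the linking system is constructed from $X$.

\section{Mapping spaces of stable retracts}\label{sec:maps}

\subsection{Geometric fixed points in cohomology}
The following lemma links the stable and the unstable theory. Let $Q$
be a subgroup of index $p$ in a finite $p$-group $P$, and identify
$P/Q$ with $C$. Put $Z=\Map(EP,BS)^Q$. This is a $C$-space with
underlying space $\Map(BQ,BS)$, and
$Z^C\simeq Z^{hC}\simeq\Map(BP,BS)$. For $x\in A$ the map $x^{\tau Q}$
is $C$-equivariant, so it induces an endomorphism $(x^{\tau Q})^*_C$
of the unstable $H^*(BC)$-module $H^*_C(Z)$.

\begin{lemma}\label{lem:Fix}
Under the isomorphism $\Fix H^*_C(Z)\cong H^*(\Map(BP,BS))$ of
\textup{(L2)},
\[ \Fix\big((x^{\tau Q})^*_C\big)=(x^{\tau P})^*. \]
In particular, $T(x^*)=(x^{\tau C})^*$.
\end{lemma}
\begin{proof}
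By (S2), $g=\Phi^Q(b_Px)$ is a self-map of the $p$-completed genuine
$C$-spectrum $\Sigma^\infty_+Z$. Its underlying map is $x^{\tau Q}$,
and $\Phi^Cg=x^{\tau P}$. A class $a\in H^n_C(Z)$ is a map of genuine
$C$-spectra $\Sigma^\infty_+Z\to\Sigma^nb_CH\Fp$. Its restriction
$\eta(a)\in H^n(BC\times Z^C)$ is a map
$\Sph[Z^C]\to\Sigma^nH\Fp^{hC}$. Naturality of the map from fixed
points to geometric fixed points gives $\Phi^Ca=j\circ\eta(a)$, where
$j$ is the suspension of the canonical map
$H\Fp^{hC}\to H\Fp^{\tau C}$. Therefore
\[ j\circ\eta(a\circ g)=\Phi^Ca\circ\Phi^Cg
 =j\circ\eta(a)\circ x^{\tau P}. \]
On homotopy groups, $j$ is the inclusion of the cohomology of $C$ in
its Tate cohomology. Being a map of $H\Fp$-modules, it thus has a left
inverse. We conclude that
\[ \eta\circ(x^{\tau Q})^*_C=\big(1\otimes(x^{\tau P})^*\big)\circ\eta. \]
By (L2), $\eta\colon H^*_C(Z)\to H^*(BC)\otimes H^*(Z^C)$ is the unit
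of the adjunction defining $\Fix$, so this is the first assertion. The
second is the case $Q=1$.
\end{proof}

\subsection{A Segal conjecture for stable retracts}
For the rest of this section, $f\colon BS\to X$ is any map with a
stable section $t$, and $\omega=tf\in A$. Then $\omega$ is idempotent,
and $f^*$ is injective with the same image as $\omega^*$. So $X$ is
connected and has cohomology of finite type. Choose a model $\{X_s\}$
for $X$. By Lemma \ref{lem:limit},
\begin{equation}\label{eq:SX}
 \Sph[X]\xrightarrow{\ \simeq\ }\lim\Sph[X_s].
\end{equation}
For a finite $p$-group $P$ put
\begin{gather*}
 M_s(P)=\Map(BP,X_s),\\
 \HH^*(P)=\colim H^*(M_s(P)),\qquad \MM(P)=\lim\Sph[M_s(P)].
\end{gather*}
Thus $\lim M_s(P)=\Map(BP,\hX)$. We work with the tower because we do
not yet know that $\HH^*(P)$ is the cohomology of its limit.

Homotopy fixed points commute with limits. Hence \eqref{eq:lambda} and
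\eqref{eq:SX} give a map
\[ \lambda_P\colon\MM(P)\longrightarrow\lim\Sph[X_s]^{hP}
 \simeq\Sph[X]^{hP}\longrightarrow\Sph[X]^{\tau P}. \]
It fits in a commutative square
\begin{equation}\label{eq:square}
\begin{CD}
 \Sph[\Map(BP,BS)] @>{f_P}>> \MM(P)\\
 @V{\simeq}VV @VV{\lambda_P}V\\
 \Sph[BS]^{\tau P} @>{f^{\tau P}}>> \Sph[X]^{\tau P},
\end{CD}
\end{equation}
where $f_P$ is induced by composition with $f$. If $Q$ is normal in
$P$, the square for $Q$ is a square of spectra with $P/Q$-action.

\begin{theorem}\label{thm:Segal}
For every finite $p$-group $P$:
\begin{itemize}
\item[(a)] the map $\HH^*(P)\to H^*(\Map(BP,BS))$ induced by $f$ is
injective, and its image is the image of $(\omega^{\tau P})^*$;
\item[(b)] $\lambda_P$ is an equivalence.
\end{itemize}
\end{theorem}
\begin{proof}
We first show that (a) implies (b) for a given $P$. By (a),
$\HH^*(P)$ has finite type, so it is the cohomology of $\MM(P)$ by
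Lemma \ref{lem:limit}. The map $f^{\tau P}$ has the section
$t^{\tau P}$. So $\Sph[X]^{\tau P}$ is bounded below, and
$(f^{\tau P})^*$ is injective with the same image as
$(\omega^{\tau P})^*$. By (a) and \eqref{eq:square}, $\lambda_P$ is a
cohomology isomorphism, and hence an equivalence.

We prove (a) by induction on $|P|$, the trivial group having been
dealt with above. Choose $Q\leq P$ of index $p$, and let $C=P/Q$ and
$Z$ be as in Lemma \ref{lem:Fix}. Both (a) and (b) hold for $Q$. By
(b), the $C$-equivariant map $f_Q$ is identified with $f^{\tau Q}$,
which has the $C$-equivariant section $t^{\tau Q}$. So
$H^*_C(\MM(Q))\to H^*_C(Z)$ is injective, with the same image as the
idempotent $(\omega^{\tau Q})^*_C$. Next, by (a) and Lemma
\ref{lem:limit} we have $\colim H^*(M_s(Q))\cong H^*(\MM(Q))$.
Comparing homotopy orbit spectral sequences, and using that $H^*(C;-)$
commutes with filtered colimits, we get the same isomorphism in Borel
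cohomology. Altogether, the map of unstable $H^*(BC)$-modules
\[ \colim H^*_C(M_s(Q))\longrightarrow H^*_C(Z) \]
is an isomorphism onto the image of the idempotent
$(\omega^{\tau Q})^*_C$.

Now apply $\Fix$. Since $M_s(Q)^{hC}=M_s(P)$, (L2) turns the displayed
map into $\HH^*(P)\to H^*(\Map(BP,BS))$. Lemma \ref{lem:Fix} turns the
idempotent into $(\omega^{\tau P})^*$. This proves (a).
\end{proof}

\begin{corollary}\label{cor:pi0}
Let $P$ be a finite $p$-group.
\begin{itemize}
\item[(a)] The map $\Rep(P,S)\to[BP,\hX]$,
$[\rho]\mapsto\hf\circ B\rho$, is surjective.
\item[(b)] If $y\in\Zp\Rep(P,S)$ is annihilated by
$\pi_0(f^{\tau P})$, then $y$ maps to zero in the free $\Zp$-module on
$[BP,\hX]$.
\item[(c)] $\hf\circ B\rho\simeq\hf\circ B\sigma$ if and only if
$f\circ B\rho\simeq f\circ B\sigma$ as maps $\Sph[BP]\to\Sph[X]$.
\end{itemize}
\end{corollary}
\begin{proof}
The ring $\HH^0(P)$ consists of the continuous functions on the
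profinite set $[BP,\hX]=\lim\pi_0M_s(P)$. By Theorem
\ref{thm:Segal}(a), the finite set $\Rep(P,S)$ has dense image, which
gives (a). In (b), Theorem \ref{thm:Segal}(b) shows that $y$ vanishes
in $\pi_0\MM(P)$, hence in the free module on $\pi_0M_s(P)$ for each
$s$. The finite set $[BP,\hX]$ injects into $\pi_0M_s(P)$ for large
$s$, and (b) follows.

For ``if'' in (c), apply $\pi_0(-)^{\tau P}$ to the stable homotopy,
evaluate on $[\id_P]$, and use (b) with $y=[\rho]-[\sigma]$. For
``only if'', note that the equivalence \eqref{eq:SX} factors through
$\Sph[\hX]$.
\end{proof}

\section{The fusion system of a cohomological transfer}
\label{sec:fusion}

In this section $f\colon BS\to X$ has a cohomological transfer $t$.
The ring $R=H^*(X)$ is then Noetherian, because $H^*(BS)$ is
Noetherian and $t^*(f^*(\mathfrak a)H^*(BS))=\mathfrak a$ for every
homogeneous ideal $\mathfrak a$ of $R$.

\subsection{Kernels}
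The next two lemmas are essentially those of \cite{DW1} and
\cite[\S7]{DW2}. We give the proofs because $X$ is not yet known to be
$p$-good.

\begin{lemma}\label{lem:null}
Let $N$ be a normal subgroup of a finite $p$-group $P$. Then
$\Map(B(P/N),\hX)\to\Map(BP,\hX)$ is an equivalence onto the union of
the components of maps which are null-homotopic on $BN$.
\end{lemma}
\begin{proof}
A subscript $0$ will denote the component of the constant maps. Since
$\Map(BP,\hX)=\Map(BN,\hX)^{h(P/N)}$, the lemma holds for a given $N$
and all $P$ once we know that $\hX\to\Map(BN,\hX)_0$ is an
equivalence.

Suppose first that $N=C$, and let $I$ be the augmentation ideal of
$R$. By (L2), $TR=\HH^*(C)$. It has the direct factor
$(TR)_0=\colim H^*(M_s(C)_0)$, whose module of indecomposables is
$TI/(TI)^2$. By (L1) this is $T(I/I^2)$, and equals $I/I^2$ because
the latter is finite. So the map $R\to(TR)_0$ induced by evaluation at
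the basepoint is surjective. The inclusion of the constant maps
induces a left inverse, which is therefore an isomorphism. Thus
$\{M_s(C)_0\}$ is a model for $X$, and
$\hX\simeq\Map(BC,\hX)_0$ by (T).

For general $N\neq1$, choose a central subgroup $C\leq N$. The case
just treated gives $\Map(B(N/C),\hX)_0\simeq\Map(BN,\hX)_0$, and we
finish by induction.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $g\colon BP\to\hX$ be a map, where $P$ is a finite $p$-group.
\begin{itemize}
\item[(a)] $\ker(g\circ B\varphi)=\varphi^{-1}(\ker g)$ for every
homomorphism $\varphi\colon P'\to P$ of finite $p$-groups.
\item[(b)] $\ker g$ is a normal subgroup of $P$, and $g$ factors up to
homotopy through $B(P/\ker g)$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), apply Lemma \ref{lem:null} to the surjections
$\langle u\rangle\to\langle\varphi(u)\rangle$. For (b) we use
induction on $|P|$, and may assume that $\ker g$ contains an element
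$u\neq1$. There is then a nontrivial normal subgroup $N$ with
$g|_{BN}$ null-homotopic. Indeed, if $P$ is cyclic, take
$N=\langle u\rangle$. Otherwise $u$ lies in a maximal subgroup $P_1$,
and we take $N=P_1\cap\ker g$. By induction this is a subgroup on
which $g$ is null-homotopic, and it is normal because $P_1$ and
$\ker g$ are invariant under conjugation. By Lemma \ref{lem:null}, $g$
factors through $B(P/N)$. Now apply the induction hypothesis to $P/N$
and use (a).
\end{proof}

\begin{proposition}\label{prop:complement}
The normal subgroup $K=\ker\hf$ has a complement $S_0$ in $S$. If
$r\colon S\to S_0$ is the projection and $f_0=f|_{BS_0}$, then
$\hf\simeq\hf_0\circ Br$, and $Br\circ t$ is a cohomological transfer
of $f_0$.
\end{proposition}
\begin{proof}
Write $\hf\simeq g\circ Bq$, where $q\colon S\to S/K$ is the quotient
map. Then $\ker g=1$ by Lemma \ref{lem:kernel}(a). By Corollary
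\ref{cor:pi0}(a), $g\simeq\hf\circ B\sigma$ for some
$\sigma\colon S/K\to S$. As $\sigma^{-1}(K)=\ker g=1$, the image $S_0$
of $\sigma$ is a complement to $K$. From $qr=q$ we get
$\hf_0\circ Br\simeq\hf$. So $f_0\circ Br$ and $f$ are stably
homotopic by Corollary \ref{cor:pi0}(c), and
\[ t^*r^*(f_0^*(a)\,b)=t^*(f^*(a)\,r^*b)=a\,t^*r^*(b).\qedhere \]
\end{proof}

\emph{From here to the end of Section \ref{sec:homotopy} we assume
that $\ker\hf=1$, and we put $\F=\F_{S,\hf}(\hX)$.}

\begin{lemma}\label{lem:relations}
\begin{itemize}
\item[(a)] For a finite $p$-group $P$, two homomorphisms
$\rho,\sigma\colon P\to S$ are $\F$-equivalent if and only if
$\hf\circ B\rho\simeq\hf\circ B\sigma$.
\item[(b)] The module $J=\{x\in A\mid fx=0\}$ is spanned by the
differences $[Q,\varphi]-[Q,\varphi']$ with $\varphi$ and $\varphi'$
$\F$-equivalent.
\end{itemize}
\end{lemma}
\begin{proof}
(a) One direction is the definition of $\F$. If
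$\hf\circ B\rho\simeq\hf\circ B\sigma$, then $\ker\rho=\ker\sigma$ by
Lemma \ref{lem:kernel}(a). So $\sigma=\psi\rho$ for an injection
$\psi\colon\rho P\to S$. Lemma \ref{lem:null}, applied to
$P\to\rho P$, shows that $\psi$ lies in $\F$.

(b) The differences lie in $J$ by Corollary \ref{cor:pi0}(c). Call
$(Q,\varphi)$ and $(Q',\varphi')$ \emph{related} if, for some
$g\in S$, we have $Q'=g^{-1}Qg$ and $\varphi'c_g^{-1}$ is
$\F$-equivalent to $\varphi$. Modulo the span of the differences, any
element of $J$ can be replaced by an $x\in J$ whose terms are pairwise
unrelated. Suppose $x\neq0$, and let $[Q,\varphi]$ be a term of
largest order. Consider the image of $x_Q[\iota_Q]$ in the free module
on $[BQ,\hX]$. By \eqref{eq:marks} and (a), only the term
$[Q,\varphi]$ contributes to the coefficient of $\hf\circ B\varphi$,
and its contribution is nonzero. Since $fx=0$, this contradicts
Corollary \ref{cor:pi0}(b).
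\end{proof}

The basis elements $[Q,\varphi]$ of $A$ are of three kinds: the
\emph{$\F$-terms}, for which $\varphi\in\Hom_\F(Q,S)$; the others with
$\varphi$ injective; and those with $\varphi$ not injective. The first
two kinds span a subring $\Ainj$, by the double coset formula. The
third kind spans a complementary submodule $\Anon$. The two basis
elements in a difference from Lemma \ref{lem:relations}(b) are always
of the same kind, and $1=[S,\id]$ is an $\F$-term. Consequently:
\begin{itemize}
\item[(P)] If $fx=f$, and $x'$ is the component of $x$ in $\Ainj$, or
its component in the span of the $\F$-terms, then $fx'=f$.
\end{itemize}
We now change the stable section twice, so that $tf$ comes to have
only $\F$-terms.

\subsection{Removing the non-injective terms}

\begin{lemma}\label{lem:Theta}
Let $\omega=tf$, where $t$ is a cohomological transfer. The component
of $\omega$ in $\Anon$ induces zero in cohomology.
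\end{lemma}
\begin{proof}
For a subgroup $V\leq S$ of order $p$, choose an isomorphism
$C\to V$. It determines a component $BC_S(V)$ of $\Map(BC,BS)$. The
trivial homomorphism determines a component $BS$. For $x\in A$, let
\[ x^{(V)}\colon\Sph[BC_S(V)]\longrightarrow\Sph[BS] \]
be the matrix entry of $x^{\tau C}$ from the former component to the
latter. Define a linear operator $\Theta$ on $A$ by
\[ \Theta(x)=\sum_Vx^{(V)}\circ\tr_{C_S(V)}, \]
where $V$ runs over representatives of the conjugacy classes of
subgroups of order $p$.

Let $x=[Q,\varphi]$. By Lemma \ref{lem:span}, $x^{(V)}$ is a sum over
the $C_S(V)$-orbits of cosets $gQ$ with $g^{-1}Vg\leq\ker\varphi$. The
contribution of such an orbit to $x^{(V)}\circ\tr_{C_S(V)}$ is
\[ [C_S(V)\cap gQg^{-1},\varphi c_g^{-1}]=[C_Q(g^{-1}Vg),\varphi]. \]
Since $N_S(V)=C_S(V)$, these orbits correspond to the $Q$-conjugacy
classes of subgroups of $\ker\varphi$ that are $S$-conjugate to $V$.
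Hence
\begin{equation}\label{eq:Theta}
 \Theta[Q,\varphi]=\sum_U\,[C_Q(U),\varphi|_{C_Q(U)}],
\end{equation}
where $U$ runs over the $Q$-conjugacy classes of subgroups of order
$p$ in $\ker\varphi$. So $\Theta$ vanishes on $\Ainj$ and maps $\Anon$
to itself. If $\ker\varphi\neq1$, the coefficient of $[Q,\varphi]$ in
\eqref{eq:Theta} is the number of subgroups of order $p$ in the
nontrivial abelian group $Z(Q)\cap\ker\varphi$, which is $1$ modulo
$p$. All other terms have smaller order. Thus $\Theta$ induces an
automorphism of the finite vector space $\Anon/p\Anon$.

Let $A_0=\{x\in A\mid x^*=0\}$, which contains $pA$. By Lemma
\ref{lem:Fix}, $(x^{(V)})^*$ is a matrix entry of $T(x^*)$, and so
$\Theta(A_0)\subseteq A_0$. The automorphism just found therefore maps
the subspace $(A_0\cap\Anon)/p\Anon$ onto itself. It follows that an
element $y\in\Anon$ lies in $A_0$ as soon as $\Theta(y)$ does. Since
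$\Theta$ vanishes on $\Ainj$, it remains to show that
$\Theta(\omega)\in A_0$.

The map $\omega^*=f^*t^*$ is $R$-linear, so $T(\omega^*)$ is
$TR$-linear by (L1). In degree zero, $TR=\HH^*(C)$ contains the
characteristic function of the null class in $[BC,\hX]$. As
$\ker\hf=1$, its image in $H^0(\Map(BC,BS))$ is the characteristic
function of the trivial component. Since $T(\omega^*)$ commutes with
multiplication by this function, $(\omega^{(V)})^*=0$ for every $V$.
Hence $\Theta(\omega)\in A_0$.
\end{proof}

\begin{proposition}\label{prop:injective}
There is a stable section $t'$ of $f$ with $t'f\in\Ainj$.
\end{proposition}
\begin{proof}
Let $\beta$ be the component of $\omega=tf$ in $\Ainj$. Then
$f\beta=f$ by (P), and $\beta^*=\omega^*$ by Lemma \ref{lem:Theta}.
The rings $A/p^nA$ are finite, so the powers $\beta^{k!}$ converge to
an idempotent $e\in\Ainj$. It satisfies $fe=f$ and $e^*=\omega^*$.

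We have $\omega e=tfe=\omega$, from which it follows that
$d=e-e\omega$ is idempotent. Also $d^*=0$. So the idempotent $1-d$ is
an equivalence, and $d=0$. Now $t'=et$ satisfies $ft'=ft=\id$ and
$t'f=e\omega=e$.
\end{proof}

\subsection{Saturation}

\begin{proposition}\label{prop:Fgenerated}
There is a stable section $t'$ of $f$ such that all terms of $t'f$ are
$\F$-terms.
\end{proposition}
\begin{proof}
Call a stable section $t'$ \emph{$n$-good} if $t'f\in\Ainj$ and all
terms of $t'f$ of order greater than $n$ are $\F$-terms. Proposition
\ref{prop:injective} provides an $|S|$-good section, and we want a
$0$-good one. So let $t'$ be $n$-good with $n\geq1$. Put $\omega=t'f$
and write $\omega=\beta+\gamma$, where $\beta$ is the component in the
span of the $\F$-terms. By (P), $\beta t'$ is a stable section. We
show that it is $(n-1)$-good.

Let $|P|\geq n$ and let $\rho\colon P\to S$ be injective. By
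\eqref{eq:marks}, $\beta_P[\rho]$ involves only classes that are
$\F$-equivalent to $\rho$. If a term $[Q,\varphi]$ of $\gamma$
contributes $[\varphi c_g^{-1}\rho]$ to $\gamma_P[\rho]$, then
$c_g^{-1}\rho$ maps $P$ onto $Q$, because $|Q|\leq n$. Since $\varphi$
is not in $\F$, this class is not $\F$-equivalent to $\rho$. Thus
$\beta_P[\rho]$ is the projection of $\omega_P[\rho]$ onto the span of
the $\F$-equivalence class of $\rho$. Now $\omega_P[\rho]$ depends
only on that class, since $\omega\circ B\rho=t'f\circ B\rho$ does.
Hence so does $\beta_P[\rho]$.

The element $1-\omega$ lies in $J\cap\Ainj$. By Lemma
\ref{lem:relations}(b) and \eqref{eq:marks}, $(1-\omega)_P[\rho]$ is
a linear combination of differences of $\F$-equivalent injective
classes. By the previous paragraph, $\beta_P$ annihilates it. So
$(\beta-\beta\omega)_P[\iota_P]=0$ for all $P\leq S$ with $|P|\geq n$.
By (M), the element $(\beta t')f=\beta\omega\in\Ainj$ differs from
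$\beta$ only in terms of order less than $n$, as required.
\end{proof}

From now on $\omega=t'f$, with $t'$ as in Proposition
\ref{prop:Fgenerated}. For $P\leq S$, the element $\omega_P[\rho]$ is
the same for all $[\rho]\in\Rep_\F(P,S)$, and we can write
\begin{equation}\label{eq:weights}
 \omega_P[\rho]=\sum_{[\sigma]\in\Rep_\F(P,S)}m(\sigma)[\sigma],
 \qquad\text{where}\quad\sum_{[\sigma]}m(\sigma)=1.
\end{equation}
The coefficients sum to $1$ because $1-\omega\in J$.

\begin{proposition}\label{prop:saturated}
The fusion system $\F$ is saturated.
\end{proposition}
\begin{proof}
We verify (F1) for a given $P\leq S$. Formula \eqref{eq:marks} is
compatible with precomposition by isomorphisms. So $m$ is constant on
the orbits of $\Aut_\F(P)$ acting on $\Rep_\F(P,S)$. By
\eqref{eq:weights} there is a class $[\sigma]$ such that $m(\sigma)$
is a unit and the orbit of $[\sigma]$ has size prime to $p$. Put
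$P'=\sigma P$. The size of that orbit is the index of $\Aut_S(P')$ in
$\Aut_\F(P')$, so $\Aut_S(P')$ is a Sylow subgroup.

Let $\psi\colon P''\to P'$ be an $\F$-isomorphism. Precomposing
\eqref{eq:weights} with $\sigma^{-1}\psi$, we see that the coefficient
of $[\psi]$ in $\omega_{P''}[\iota_{P''}]$ is the unit $m(\sigma)$.
By \eqref{eq:marks}, $\omega$ therefore has a term $[Q,\varphi]$ for
which the set
\[ \Omega=\big\{gQ\in(S/Q)^{P''}\;\big|\;
 [\varphi c_g^{-1}|_{P''}]=[\psi]\text{ in }\Rep(P'',S)\big\} \]
has size prime to $p$. The group $N_\psi$ acts on $\Omega$ by left
multiplication, because $[\psi c_n^{-1}]=[\psi]$ for $n\in N_\psi$.
Being a $p$-group, it fixes some $gQ\in\Omega$. Then
$\varphi c_g^{-1}$ is defined on $N_\psi$ and lies in $\F$. After
composition with a conjugation in $S$, it extends $\psi$.
\end{proof}

\section{Homotopy type of a space with a cohomological transfer}
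\label{sec:homotopy}

We keep the map $f$, the fusion system $\F$ and the idempotent
$\omega$ of \eqref{eq:weights}. The next lemma says that $\hf|_{BP}$
is centric in the sense of Dwyer--Kan \cite{DK} when $P$ is
$\F$-centric.

\begin{lemma}\label{lem:centric}
For an $\F$-centric subgroup $P\leq S$, composition with $\hf|_{BP}$
is a homotopy equivalence
\[ \Map(BP,BP)_{\id}\longrightarrow\Map(BP,\hX)_{\hf|_{BP}}. \]
\end{lemma}
\begin{proof}
Put $D=\Map(BP,BP)_{\id}\simeq BZ(P)$ and $\RR=\Rep_\F(P,S)$. For
$Q\leq S$ and $\rho\in\Hom_\F(P,Q)$ we have $C_Q(\rho P)=Z(\rho P)$,
so composition with $B\rho$ is an equivalence
\begin{equation}\label{eq:D}
 D\xrightarrow{\ \simeq\ }\Map(BP,BQ)_{B\rho}.
\end{equation}
By Lemma \ref{lem:relations}(a), the components of $\Map(BP,BS)$ lying
over the component of $\hf|_{BP}$ are those indexed by $\RR$. We
identify their union with $\RR\times D$ using \eqref{eq:D}.

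Let $[Q,\varphi]$ be an $\F$-term. By Lemma \ref{lem:span},
$[Q,\varphi]^{\tau P}$ preserves the summand $\Sph[\RR\times D]$ and
its complement. Each component of $\Map(BP,BQ)$ over $\RR\times D$ is
a copy of $D$ by \eqref{eq:D}. Both $B\iota_Q$ and $B\varphi$ send it
to a copy of $D$ in $\RR\times D$ by a map homotopic to the identity.
So $[Q,\varphi]^{\tau P}$ acts on $\bigvee_\RR\Sph[D]$ by the matrix
of scalars $[Q,\varphi]_P$. The same then holds for $\omega$. By
\eqref{eq:weights}, $(\omega^{\tau P})^*$ sends a family
$(a_\sigma)\in\prod_\RR H^*(D)$ to the constant family with value
$\sum m(\sigma)a_\sigma$, and its image there is the diagonal.

Let $M_s'\subseteq M_s(P)$ be the component determined by $f|_{BP}$.
By Theorem \ref{thm:Segal}(a), the direct factor $\colim H^*(M'_s)$ of
$\HH^*(P)$ maps isomorphically onto this diagonal, and hence onto the
copy of $H^*(D)$ indexed by $\iota_P$. So $\{M'_s\}$ is a model for
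$D$. As $D$ is $p$-complete, (T) gives
$D\simeq\lim M'_s=\Map(BP,\hX)_{\hf|_{BP}}$.
\end{proof}

\begin{proposition}\label{prop:equivalence}
The map $f^*$ is an isomorphism from $H^*(X)$ onto the $\F$-stable
classes. There are a centric linking system $\Link$ associated to $\F$
and an equivalence $h\colon\ClSp\to\hX$ with
$h\circ\theta\simeq\hf$. The space $X$ is $p$-good.
\end{proposition}
\begin{proof}
We know that $f^*$ is injective, and its image consists of
$\F$-stable classes by Corollary \ref{cor:pi0}(c). Conversely, by
Lemma \ref{lem:relations}(b) an $\F$-stable class $a$ is annihilated
by every element of $J$. In particular $a=\omega^*a$, which lies in
the image of $f^*$.

Let $\mathcal O$ be the full subcategory of the $\infty$-category of
spaces over $\hX$ on the objects $\hf|_{BP}$, for $P$ an $\F$-centric
subgroup. The space of morphisms from $BP$ to $BQ$ in $\mathcal O$ is
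the homotopy fibre of
\[ \Map(BP,BQ)\longrightarrow\Map(BP,\hX) \]
over $\hf|_{BP}$. By Lemma \ref{lem:relations}(a), the components
lying over that of $\hf|_{BP}$ are indexed by $\Rep_\F(P,Q)$. By
\eqref{eq:D} and Lemma \ref{lem:centric}, each of them maps to it by
an equivalence. So the homotopy fibre is the discrete set
$\Rep_\F(P,Q)$, and $\mathcal O\simeq\mathcal O(\F^c)$. The forgetful
functor $\widetilde B$ from $\mathcal O$ to spaces lifts
$P\mapsto BP$, and its colimit comes with a map to $\hX$. By (F3) we
obtain a centric linking system $\Link$ and a map
$h_0\colon|\Link|\to\hX$ whose restriction to $BS$ is $\hf$.

The composite
\[ H^*(X)\cong\colim H^*(X_s)\longrightarrow H^*(|\Link|)
 \xrightarrow{\ \theta^*\ }H^*(BS) \]
is $f^*$. By (F2) and the first paragraph, $\theta^*$ and $f^*$ are
injective and have the same image. So $h_0$ makes $\{X_s\}$ a model
for $|\Link|$, and by (T) it induces the required equivalence $h$.
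Finally, $|\Link|$ is $p$-good, so $\colim H^*(X_s)\to H^*(\hX)$ is an
isomorphism. Hence so is $H^*(\hX)\to H^*(X)$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Both hypotheses are needed}\label{sec:examples}

A cohomological transfer provides a stable section, and an
$H^*(X)$-linear retraction in cohomology which commutes with the
Steenrod operations. Neither of these alone gives the conclusion of
Theorem \ref{thm:main}, even for homotopy monomorphisms.

\begin{example}
For elementary abelian $S$, the argument of \cite{R} rests on the
retraction in cohomology. This does not suffice for other groups. Let
$S=\mathbb Z/p^2$ and $X=(BS^1)^\wedge_p$, and let $f$ be induced by
the inclusion $S\leq S^1$. Then $H^*(BS)=\Lambda[x]\otimes\Fp[y]$ and
$H^*(X)=\Fp[y]$. Steenrod operations of positive degree vanish on $x$.
So the projection with kernel $x\Fp[y]$ is linear over both $H^*(X)$
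and the Steenrod algebra. The space $X$ is simply connected and
$p$-complete, and $f$ is a homotopy monomorphism. But $\pi_2(X)$ is
infinite, so $X$ is not the classifying space of any $p$-local finite
group \cite[Proposition 5.3]{R}.
\end{example}

\begin{example}
Let $S=C\times C$, with coordinate inclusions $i_1,i_2\colon C\to S$.
Let $f\colon BS\to X$ be the pointed homotopy coequalizer of $Bi_1$
and $Bi_2$. Then $\Sigma^\infty X$ is the cofibre of
$Bi_1-Bi_2\colon\Sigma^\infty BC\to\Sigma^\infty BS$. The first
projection is a left inverse of this map. So $f$ has a stable section,
and
\[ H^*(X)=\{a\in H^*(BS)\mid i_1^*a=i_2^*a\}. \]
This ring contains the invariants of the interchange of the factors.
Hence $f$ is a homotopy monomorphism, and $\ker\hf=1$. It also
contains $y_1y_2$, $y_1^2y_2$ and $y_1y_2^2$, where
$y_1,y_2\in H^2(BS)$ are the Bocksteins of the two coordinates. An
automorphism of $S$ that fixes these three classes is the identity.
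Thus in $\F=\F_{S,\hf}(\hX)$ the group $\Aut_\F(S)$ is trivial,
although the two coordinate subgroups are $\F$-isomorphic. In a
saturated fusion system over an abelian group, every morphism extends
to the whole group. So $\F$ is not saturated.
\end{example}

\begin{thebibliography}{99}

\bibitem{AKO} M. Aschbacher, R. Kessar and B. Oliver, \emph{Fusion
systems in algebra and topology}, London Math. Soc. Lecture Note Ser.
391, Cambridge Univ. Press, 2011.

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits,
completions and localizations}, Lecture Notes in Math. 304, Springer,
1972.

\bibitem{BLO2} C. Broto, R. Levi and B. Oliver, \emph{The homotopy
theory of fusion systems}, J. Amer. Math. Soc. 16 (2003), 779--856.

\bibitem{BLO3} C. Broto, R. Levi and B. Oliver, \emph{Discrete models
for the $p$-local homotopy theory of compact Lie groups and
$p$-compact groups}, Geom. Topol. 11 (2007), 315--427.

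\bibitem{BS} R. Burklund and V. Subramanian, \emph{Fixed points via
tilting}, arXiv:2611.01985.

\bibitem{Car} G. Carlsson, \emph{Equivariant stable homotopy and
Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984), 189--224.

\bibitem{Car2} G. Carlsson, \emph{Equivariant stable homotopy and
Sullivan's conjecture}, Invent. Math. 103 (1991), 497--525.

\bibitem{Ch} A. Chermak, \emph{Fusion systems and localities}, Acta
Math. 211 (2013), 47--139.

\bibitem{DS} E. Dror Farjoun and J. Smith, \emph{A geometric
interpretation of Lannes' functor $T$}, Ast\'erisque 191 (1990),
87--95.

\bibitem{DK} W. G. Dwyer and D. M. Kan, \emph{Centric maps and
realization of diagrams in the homotopy category}, Proc. Amer. Math.
Soc. 114 (1992), 575--584.

\bibitem{DW1} W. G. Dwyer and C. W. Wilkerson, \emph{Spaces of null
homotopic maps}, Ast\'erisque 191 (1990), 97--108.

\bibitem{DW2} W. G. Dwyer and C. W. Wilkerson, \emph{Homotopy
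fixed-point methods for Lie groups and finite loop spaces}, Ann. of
Math. 139 (1994), 395--442.

\bibitem{DZ} W. G. Dwyer and A. Zabrodsky, \emph{Maps between
classifying spaces}, Algebraic topology, Barcelona 1986, Lecture Notes
in Math. 1298, Springer, 1987, 106--119.

\bibitem{Lan} J. Lannes, \emph{Sur les espaces fonctionnels dont la
source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire},
Publ. Math. IH\'ES 75 (1992), 135--244.

\bibitem{LMM} L. G. Lewis, J. P. May and J. E. McClure,
\emph{Classifying $G$-spaces and the Segal conjecture}, Current trends
in algebraic topology, CMS Conf. Proc. 2, 1982, 165--179.

\bibitem{LMS} L. G. Lewis, J. P. May and M. Steinberger,
\emph{Equivariant stable homotopy theory}, Lecture Notes in Math.
1213, Springer, 1986.

\bibitem{MSZ} J. P. May, V. P. Snaith and P. Zelewski, \emph{A further
generalization of the Segal conjecture}, Quart. J. Math. Oxford 40
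(1989), 457--473.

\bibitem{Mor} F. Morel, \emph{Ensembles simpliciaux profinis et
interpr\'etation g\'eom\'etrique du foncteur $T$}, Bull. Soc. Math.
France 124 (1996), 347--373.

\bibitem{Nik} T. Nikolaus, \emph{The generalized Segal conjecture and
the coalgebraic Frobenius}, arXiv:2611.33372.

\bibitem{Puig} L. Puig, \emph{Frobenius categories versus Brauer
blocks}, Progr. Math. 274, Birkh\"auser, 2009.

\bibitem{R} K. Ragnarsson, \emph{Retractive transfers and $p$-local
finite groups}, arXiv:math/0510374.

\bibitem{RS} K. Ragnarsson and R. Stancu, \emph{Saturated fusion
systems as idempotents in the double Burnside ring}, Geom. Topol. 17
(2013), 839--904. We refer to the version arXiv:0911.0085 dated
October 30, 2009.

\bibitem{RSS} S. P. Reeh, T. M. Schlank and N. Stapleton,
\emph{Evaluation maps and transfers for free loop spaces II},
arXiv:2109.13988.

\bibitem{RoSh} K. Roberts and S. Shpectorov, \emph{On the definition
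of saturated fusion systems}, J. Group Theory 12 (2009), 679--687.

\bibitem{Sub} V. Subramanian, \emph{The Segal conjecture for large
objects and semiadditive lifts}, arXiv:2610.40209.

\end{thebibliography}

\end{document}
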